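\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\discr}{discr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{\bf On the Artin--Mumford invariant of rationally connected threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
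We determine the groups that occur as the torsion of $H^3(X,\Z)$ for a smooth projective threefold $X$ fibred in del Pezzo surfaces over $\PP^1$. There are exactly eleven. In particular, there are unirational threefolds with Brauer group $\Z/3$ and rationally connected threefolds with Brauer group $\Z/5$. We also give two explicit singular Fano threefolds with unramified Brauer classes of order $7$ and $11$.
\end{abstract}

\centerline{\small{AMS Classification 2020: 14F22, 14E08, 14J30, 14M22}}

\section{Introduction}

Let $X$ be a smooth complex projective variety. The group $H^3(X,\Z)_{\tors}$ is a stable birational invariant, and it equals the Brauer group $\Br(X)$ when $X$ is rationally connected. Artin and Mumford \cite{AM} used it in 1972 to exhibit a unirational threefold that is not stably rational. Their example has $2$-torsion. We study which other groups occur for rationally connected threefolds, and in particular whether odd torsion is possible.

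Without rational connectedness, every finite abelian group occurs in dimension three (see \cite{Verjovsky}). In large dimension, every prime occurs for unirational varieties \cite{Saltman}. In dimension four, cubic surface bundles give $3$-torsion \cite{ABP,Pirutka}. In dimension three, the answer is classical for conic bundles over rational surfaces, which give exactly the groups $(\Z/2)^k$ (see \cite{AM} and \cite[Section 6]{Prokhorov}). Smooth Fano threefolds give only the trivial group, although $\Z/2$ occurs for smooth Fano fourfolds \cite{OR}. To our knowledge, no rationally connected threefold with odd torsion in $H^3$ has appeared in the literature.

We say that a threefold is \emph{del Pezzo fibred} if its function field is that of a smooth del Pezzo surface over $\C(\PP^1)$. Such a threefold is rationally connected \cite{GHS}. For these threefolds we obtain a complete answer.

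\begin{thm}\label{main}
A group is the Brauer group of a smooth projective del Pezzo fibred threefold if and only if it is one of the following:
\begin{equation}\label{list}
\begin{gathered}
0,\quad \Z/2,\quad \Z/3,\quad \Z/4,\quad \Z/5,\quad \Z/6,\\
(\Z/2)^2,\quad (\Z/2)^3,\quad (\Z/2)^4,\quad \Z/2\times\Z/4,\quad (\Z/3)^2.
\end{gathered}
\end{equation}
\end{thm}

The Brauer group of the threefold embeds in that of the generic fibre. The possibilities for the latter were computed by Swinnerton-Dyer \cite{SD} and Corn \cite{Corn}. Their list is much longer, and contains for instance $(\Z/2)^8$, $(\Z/3)^4$ and $(\Z/5)^2$. The difficulty is to decide which classes extend across the singular fibres, on which we make no assumption. We do so by attaching a definite lattice to the fibration and showing that the monodromy acts trivially on its discriminant group.

The examples that we construct include unirational ones.

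\begin{cor}\label{unirational}
There are smooth projective unirational threefolds $X$ with $H^3(X,\Z)_{\tors}\simeq\Z/3$, and others with $H^3(X,\Z)_{\tors}\simeq\Z/4$.
\end{cor}

By the minimal model program, a rationally connected threefold is birational to a conic bundle over a rational surface, to a del Pezzo fibration over $\PP^1$, or to a terminal $\Q$-factorial Fano threefold of Picard rank one. It is called \emph{solid} if it has no model of the first two kinds.

\begin{cor}\label{nonsolid}
The Brauer groups of smooth projective rationally connected threefolds that are not solid are exactly the groups $(\Z/2)^k$, $k\geq0$, together with
$$\Z/3,\quad \Z/4,\quad \Z/5,\quad \Z/6,\quad \Z/2\times\Z/4,\quad (\Z/3)^2.$$
\end{cor}

Solid threefolds produce new primes. Let $x_3,x_4,x_6,t,w$ be coordinates on $\PP(3,4,6,2p,3p)$. Write $a_1,a_2,a_3$ for the roots of $a^3+x_4a-x_6$, and $r_1,r_2$ for the roots of $r^2-x_3r+x_6$. The equation
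\begin{equation}\label{Zp}
w^2+(r_1^p+r_2^p)\,w+(t+a_1^p)(t+a_2^p)(t+a_3^p)=0
\end{equation}
is symmetric in the $a_i$ and in the $r_j$, so it defines a hypersurface $Z_p$ of degree $6p$.

\begin{thm}\label{large}
For $p=7$ and $p=11$, any resolution of $Z_p$ is a rationally connected threefold whose Brauer group contains an element of order $p$.
\end{thm}

By Corollary \ref{nonsolid}, every threefold stably birational to $Z_7$ or $Z_{11}$ is solid. Kawamata's boundedness theorem \cite{Kawamata} implies that solid threefolds contribute only finitely many groups. We do not determine this last finite list.

Section \ref{lattices} contains the lattice theory. In Section \ref{vanishing} we express the Brauer group of a del Pezzo fibration through its vanishing lattice, and we find the constraint on the monodromy (Proposition \ref{key}). Theorem \ref{main} and its corollaries are proved in Section \ref{proofmain}. Section \ref{examples} proves Theorem \ref{large} and uses only Section \ref{reminders}.

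\section{Definite lattices of rank at most eight}\label{lattices}
\subsection{Root sublattices of $E_8$}

For a lattice $T$ we write $T_\Q=T\otimes\Q$. We denote by $T^\vee\subset T_\Q$ the dual lattice and put $\discr T=[T^\vee:T]$. A \emph{root} is a vector $\delta$ with $\delta^2=2$. It is primitive, and the reflection $s_\delta(x)=x-(x\cdot\delta)\delta$ acts trivially on $T^\vee/T$. A \emph{root sublattice} is a sublattice $R$ generated by roots. Its Weyl group $W(R)$ is generated by the reflections in the roots of $R$.

\begin{lemma}\label{roots}
The groups $(E_8/R)_{\tors}$, where $R$ runs over the root sublattices of $E_8$, are exactly those of (\ref{list}).
\end{lemma}

\begin{proof}
The roots of $E_8$ lying in $R_\Q$ have a basis of simple roots that extends to one of $E_8$ \cite[VI, \S1.7, Proposition 24]{Bourbaki}. Adding the remaining simple roots to $R$ gives a root sublattice $R'$ of rank $8$ with $E_8/R'\simeq(E_8/R)_{\tors}$. The root sublattices of rank $8$ are classical \cite{Dynkin}. They are listed here with their quotients.
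$$
\begin{array}{l|l@{\qquad\quad}l|l}
R' & E_8/R' & R' & E_8/R'\\ \hline
E_8 & 0 & 2D_4,\ D_6+2A_1 & (\Z/2)^2\\
D_8,\ E_7+A_1 & \Z/2 & D_4+4A_1 & (\Z/2)^3\\
A_8,\ E_6+A_2 & \Z/3 & 8A_1 & (\Z/2)^4\\
A_7+A_1,\ D_5+A_3 & \Z/4 & 2A_3+2A_1 & \Z/2\times\Z/4\\
2A_4 & \Z/5 & 4A_2 & (\Z/3)^2\\
A_5+A_2+A_1 & \Z/6 & &
\end{array}
$$
The lattices on the left are obtained by deleting one node from the extended Dynkin diagram. The quotient is then cyclic, of order the mark of that node. On the right, the quotient has order $\sqrt{\discr R'}$ and embeds in $R'^\vee/R'$. This determines it, except for $2A_3+2A_1$, where we also use the inclusion in $D_5+A_3$.
\end{proof}

\subsection{Isometries acting trivially on the discriminant group}

\begin{prop}\label{smallrank}
Let $V$ be an even positive definite lattice of rank at most $8$. Let $\Gamma$ be a group of isometries of $V$ such that:
\begin{itemize}
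\item[(i)] $\Gamma$ acts trivially on $V^\vee/V$,
\item[(ii)] $V^\Gamma=0$.
\end{itemize}
Then either the roots of $V$ span $V_\Q$, or $\rk V=8$ and $V=2V^\vee$.
\end{prop}

The passage to a coinvariant lattice without roots follows Nikulin \cite{Nikulin}. Discriminants attached to an isometry of prime order are studied in a similar way in \cite{BNS} and \cite[Section 2]{Menet}.

\begin{proof}
Suppose that the roots do not span $V_\Q$. Let $W$ be the group generated by their reflections, and let $O$ be the group of all isometries acting trivially on $V^\vee/V$. The group $W$ fixes a nonzero vector and $O$ does not, so $O\neq W$. Since $W$ is transitive on the systems of positive roots, the stabilizer in $O$ of one such system is nontrivial. Choose an element $g$ of prime order $p$ in this stabilizer.

Put $N=(V^g)^\perp\neq0$. The sum of the positive roots is fixed by $g$ and is orthogonal to no root. So $N$ contains no root, and its nonzero vectors have square at least $4$.

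As $N$ is primitive, the orthogonal projection $V^\vee\to N^\vee$ is onto. Therefore
$$(g-1)N^\vee=(g-1)V^\vee\subset V\cap N_\Q=N.$$
The characteristic polynomial of $g$ on $N$ is a power $\Phi_p^m$ of the cyclotomic polynomial. Hence $n:=\rk N=(p-1)m$, and
\begin{equation}\label{discbound}
\discr N\leq[N^\vee:(g-1)N^\vee]=p^m\leq2^n.
\end{equation}
If $\gamma_n$ is Hermite's constant, we obtain
$$4\leq\gamma_n(\discr N)^{1/n}\leq2\gamma_n.$$
It is known that $\gamma_n<2$ for $n\leq7$ and that $\gamma_8=2$ \cite[Chapter 1]{CS}. So $n=8$, and both inequalities in (\ref{discbound}) are equalities. This gives $N=V$, $p=2$, $g=-1$ and $V=2V^\vee$.
\end{proof}

\section{The vanishing lattice of a del Pezzo fibration}\label{vanishing}
\subsection{Reminders on Brauer groups}\label{reminders}

We use the following standard facts, which can be found in \cite{CTS}. Valuations are discrete, of rank one and trivial on $\C$.
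\begin{itemize}
\item[(B1)] If $X$ is smooth and projective, then $\Br(X)$ is the group of \emph{unramified} classes of $\Br(\C(X))$, that is, of those whose residue at every valuation is zero. Restriction and corestriction along a finite field extension preserve unramified classes.
\item[(B2)] If $X$ is moreover rationally connected, then
$$\Br(X)\simeq H^3(X,\Z)_{\tors}\simeq\Hom(H_2(X,\Z)_{\tors},\Q/\Z).$$
\item[(B3)] Let $K$ be $\C(\PP^1)$ or $\C((\tau))$, and let $S$ be a del Pezzo surface over $K$. Since $K$ has cohomological dimension one, the Hochschild--Serre spectral sequence gives
$$\Br(S)\simeq H^1(\Gamma,\Pic S_{\overline K}),$$
where $\Gamma$ is the image of the Galois group in the automorphism group of $\Pic S_{\overline K}$.
\end{itemize}

\subsection{The torsion of the second homology group}\label{setup}

In the rest of Section \ref{vanishing}, $f:X\to\PP^1$ is a morphism from a smooth projective threefold whose generic fibre is a del Pezzo surface. By resolution of singularities, every del Pezzo fibred threefold has such a model.

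Choose a nonempty affine open set $U\subset\PP^1$ over which $f$ is smooth with del Pezzo fibres, and let $F$ be one of these fibres. Put
$$\Lambda=H^2(F,\Z)=H_2(F,\Z),$$
with the \emph{opposite} of the intersection form. This lattice is unimodular. Its sublattice $K_F^\perp$ is even and positive definite. It embeds primitively in $E_8$, as one sees by blowing up $F$ to degree one.

The monodromy group $\Gamma$ fixes $K_F$, so it is finite. We put $\Lambda_\Gamma=(\Lambda^\Gamma)^\perp$. This is a primitive sublattice of $K_F^\perp$.

\begin{defi}
The \emph{vanishing lattice} of $f$ is $V=\ker\left(\Lambda\to H_2(X,\Z)\right)$.
\end{defi}

\begin{prop}\label{torsion}
The lattice $V$ is a $\Gamma$-stable sublattice of finite index in $\Lambda_\Gamma$, and
$$H_2(X,\Z)_{\tors}\simeq\Lambda_\Gamma/V.$$
\end{prop}

\begin{proof}
A cycle in $F$ and its transport along a loop are homologous in $X$. So $(\gamma-1)\Lambda\subset V$ for all $\gamma\in\Gamma$. In particular $V$ is $\Gamma$-stable and $V_\Q\supset(\Lambda_\Gamma)_\Q$. On the other hand, $V$ is orthogonal to the image of $H^2(X,\Q)$. This image is $\Lambda_\Q^\Gamma$ by the invariant cycle theorem \cite[4.1.1]{Deligne}. Hence $V$ has finite index in $\Lambda_\Gamma$, and $(\Lambda/V)_{\tors}=\Lambda_\Gamma/V$.

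It remains to see that every torsion class of $H_2(X,\Z)$ comes from $\Lambda$. Put $X_U=f^{-1}(U)$ and $D=X\smallsetminus X_U$. By duality, $H_2(X,X_U;\Z)\simeq H^4(D,\Z)$, which is free on the components of $D$. So every torsion class comes from $H_2(X_U,\Z)$. Finally, $F$ is simply connected and $U$ has the homotopy type of a graph. The Leray--Serre spectral sequence then shows that $\Lambda\to H_2(X_U,\Z)$ is onto.
\end{proof}

\subsection{The action of the monodromy on the discriminant group}

\begin{prop}\label{key}
The group $\Gamma$ acts trivially on $V^\vee/V$.
\end{prop}

\begin{proof}
The group $\Gamma$ is generated by the local monodromies around the points of $\PP^1\smallsetminus U$, so it suffices to treat one of them, say $\gamma$. Let $\Delta$ be a small closed disc around the corresponding point. After parallel transport, we may assume that $F$ lies over $\partial\Delta$. The oriented $5$-manifold $M=f^{-1}(\partial\Delta)$ bounds $f^{-1}(\Delta)$, so its class in $H_5(X,\Z)$ is zero.

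Let $x,y\in V^\vee\subset\Lambda_\Q$. The homomorphism $\Lambda\to\Q/\Z$ given by $\lambda\mapsto x\cdot\lambda$ vanishes on $V$. Since $\Q/\Z$ is divisible, it extends from $\Lambda/V$ to $H_2(X,\Z)$. This gives a class $a\in H^2(X,\Q/\Z)$ whose restriction to
$$H^2(F,\Q/\Z)=\Lambda_\Q/\Lambda$$
is the class of $x$. In the same way, $y$ gives a class $b$. If $\beta:H^2(X,\Q/\Z)\to H^3(X,\Z)$ is the Bockstein map, then
\begin{equation}\label{bounding}
\langle\beta(a)\cup b,[M]\rangle=0\quad\text{in }\Q/\Z.
\end{equation}

We now compute this number on $M$. The fibre $F$ has no odd cohomology. So, for any abelian group $A$, the Wang sequence reads
$$0\to H^2(M,A)\to\Lambda\otimes A\xrightarrow{\ \gamma-1\ }\Lambda\otimes A\xrightarrow{\ i_!\ }H^3(M,A)\to0,$$
where $i_!$ is the Gysin map of the inclusion $F\subset M$. In these terms, the Bockstein map of $M$ is the connecting map of the snake lemma for $\gamma-1$ acting on
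$$0\to\Lambda\to\Lambda_\Q\to\Lambda_\Q/\Lambda\to0.$$
Thus $(\gamma-1)x\in\Lambda$ and $\beta(a)_{|M}=\pm\, i_!((\gamma-1)x)$. By the projection formula, the left side of (\ref{bounding}) equals $\pm((\gamma-1)x)\cdot y$ modulo $\Z$.

So the vector $(\gamma-1)x\in V_\Q$ pairs integrally with every $y\in V^\vee$. It therefore lies in $V$.
\end{proof}

\section{Proof of Theorem \ref{main} and consequences}\label{proofmain}
\subsection{The list is necessary}

We keep the notation of Section \ref{setup}. By (B2) and Proposition \ref{torsion}, $\Br(X)$ is isomorphic to $\Lambda_\Gamma/V$. We have $V^\Gamma=0$, so Proposition \ref{key} allows us to apply Proposition \ref{smallrank}. There are two cases.

Suppose first that the roots of $V$ generate a sublattice $R$ of finite index. Since $\Lambda_\Gamma$ is primitive in $E_8$, the group $\Lambda_\Gamma/V$ is a quotient of $\Lambda_\Gamma/R=(E_8/R)_{\tors}$. The list (\ref{list}) is closed under quotients, so Lemma \ref{roots} concludes.

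Suppose now that $\rk V=8$ and $V=2V^\vee$. Then $\Lambda_\Gamma=E_8$ and $\discr V=2^8$, so $\Lambda_\Gamma/V$ has order $2^4$. It is contained in $V^\vee/V$, which is killed by $2$. Hence it is $(\Z/2)^4$.

\subsection{Fibrations with prescribed monodromy}

Together with Lemma \ref{roots}, the next proposition completes the proof of Theorem \ref{main}.

\begin{prop}\label{existence}
Let $n\in\{6,7,8\}$ and let $R\subset E_n$ be a root sublattice. There is a smooth projective threefold $X\to\PP^1$, with generic fibre a del Pezzo surface of degree $9-n$, such that
$$\Br(X)\simeq\Hom((E_n/R)_{\tors},\Q/\Z).$$
\end{prop}

Put $K=\C(\PP^1)$. Let $\Lambda$ be the Picard lattice of a complex del Pezzo surface of degree $9-n$, with the same sign as before. Then $E_n$ is the orthogonal complement of the canonical class. We need two lemmas.

\begin{lemma}\label{H1}
We have $H^1(W(R),\Lambda)\simeq\Hom((E_n/R)_{\tors},\Q/\Z)$. In particular, $H^1(\langle s_\delta\rangle,\Lambda)=0$ for every root $\delta\in E_n$.
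\end{lemma}

\begin{proof}
Put $W=W(R)$. The group $H^1(W,\Lambda)$ is the cokernel of $\Lambda_\Q^W\to(\Lambda_\Q/\Lambda)^W$. Since roots are primitive, $x\in\Lambda_\Q$ is fixed by $s_\delta$ modulo $\Lambda$ if and only if $x\cdot\delta\in\Z$. As $\Lambda$ is unimodular, the above map is therefore
$$\Hom(\Lambda/R,\Q)\to\Hom(\Lambda/R,\Q/\Z).$$
Its cokernel is the dual of $(\Lambda/R)_{\tors}=(E_n/R)_{\tors}$. The last assertion is the case $R=\Z\delta$.
\end{proof}

The second lemma twists the moduli space of marked surfaces, as Elsenhans and Jahnel do over $\Q$ \cite{EJ}. It uses the following consequence of \cite{GHS} and \cite[IV.6.10]{KollarBook}:
\begin{itemize}
\item[$(*)$] the $K$-points of a geometrically rational $K$-variety are Zariski dense.
\end{itemize}

\begin{lemma}\label{twist}
Let $L/K$ be a Galois extension whose group $\Gamma$ is a subgroup of $W(E_n)$. There is a del Pezzo surface $S$ of degree $9-n$ over $K$ such that $\Pic S_{\overline K}\simeq\Lambda$, with Galois action given by $\Gamma\subset W(E_n)$.
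\end{lemma}

\begin{proof}
A marking of a del Pezzo surface is an isometry of its Picard lattice with $\Lambda$ preserving the canonical class. It presents the surface as the blow-up of $\PP^2$ in $n$ ordered points in general position. A unique projective transformation sends the first four to the standard frame. So marked surfaces have a fine moduli space $\mathcal M$, which is an open subset of $(\PP^2)^{n-4}$ (see \cite{DO}). The group $W(E_n)$ acts on $\mathcal M$ and on the universal family by changing the marking.

The quotient $(\mathcal M\times_\C\Spec L)/\Gamma$ is a geometrically rational $K$-variety, so it has a $K$-point by $(*)$. Such a point is a $\Gamma$-equivariant morphism $\Spec L\to\mathcal M$. The pull-back of the universal family is a marked surface over $L$ with a semilinear action of $\Gamma$. By Galois descent it comes from a surface $S$ over $K$, which has the required Galois action.
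\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
Let $s_1,\dots,s_m$ be reflections in roots generating $W(R)$. Apply the Riemann existence theorem to the tuple $(s_1,s_1,\dots,s_m,s_m)$. We obtain a Galois extension $L/K$ with group $W(R)$ in which every nontrivial inertia group is generated by the reflection in a root. Let $S$ be the surface given by Lemma \ref{twist}, and let $X\to\PP^1$ be a smooth projective model with generic fibre $S$. By (B3) and Lemma \ref{H1},
$$\Br(X)\subset\Br(S)\simeq\Hom((E_n/R)_{\tors},\Q/\Z).$$

We show that every $\alpha\in\Br(S)$ is unramified. Let $\nu$ be a valuation of $K(S)$. If $\nu$ is trivial on $K$, it has a centre on the proper surface $S$, so the residue of $\alpha$ is zero. Otherwise $\nu$ lies over a point $P\in\PP^1$, and the completion $K(S)_\nu$ contains the completion $K_P$. The map $\Br(S)\to\Br(K(S)_\nu)$ then factors through $\Br(S_{K_P})$. The Galois group of $K_P$ acts on $\Lambda$ trivially or through one reflection. So $\Br(S_{K_P})=0$ by (B3) and Lemma \ref{H1}, and the residue is again zero. By (B1), $\Br(X)=\Br(S)$.
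\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{unirational}]
Deleting the node with mark $3$ from the extended diagram of $E_6$ gives $3A_2\subset E_6$, with quotient $\Z/3$. Deleting the node with mark $4$ from that of $E_7$ gives $2A_3+A_1\subset E_7$, with quotient $\Z/4$. Apply Proposition \ref{existence} to these two lattices. The generic fibre $S$ has degree $3$ or $2$, and $S(K)$ is dense by $(*)$.

A smooth cubic surface with a rational point is unirational over its ground field \cite{KollarCubic}. So is a del Pezzo surface of degree $2$ with a rational point outside the exceptional curves and the ramification curve of the anticanonical map \cite{STV}. Hence $S$ is unirational over $K$, and $X$ is unirational over $\C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonsolid}]
The case of del Pezzo fibrations is Theorem \ref{main}. For conic bundles we quote the following results from \cite{AM} and \cite[Sections 3 and 6]{Prokhorov}. Every conic bundle over a rational surface has a standard model. If its discriminant curve is empty, it is rational. If the discriminant has $c\geq1$ connected components, the Brauer group is $(\Z/2)^{c-1}$. Moreover, any smooth curve on a smooth projective rational surface, with a nontrivial \'etale double cover of each component, is the discriminant of a standard conic bundle. Taking $c$ smooth fibres of a rational elliptic surface, we see that every $c$ occurs.
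\end{proof}

\section{Classes of order $7$ and $11$}\label{examples}

Throughout this section $p\in\{7,11\}$. We first prove that $Z_p$ is rationally connected. We then construct an unramified class on a quotient of a complete intersection by $(\Z/p)^2$, and descend it to $Z_p$.

\subsection{The threefold $Z_p$}

\begin{prop}\label{RC}
The variety $Z_p$ is a Fano threefold with klt singularities. Its resolutions are rationally connected.
\end{prop}

\begin{proof}
Let $C\subset\C^5$ be the affine cone defined by (\ref{Zp}). Put $k=r_1^p+r_2^p$ and $P(t)=\prod(t+a_i^p)$. With $y=w+k/2$, the fibres of the flat map $(x_4,x_6):C\to\C^2$ are the surfaces
$$y^2=\tfrac14k(x_3)^2-P(t).$$
\begin{itemize}
\item If $x_6\neq0$, then $k^2=r_1^{2p}+r_2^{2p}+2x_6^p$ is the Chebyshev polynomial of degree $2p$ in $x_3$, up to affine changes of source and target. Its critical points are nondegenerate. So the fibre has only singularities of type $A_1$ or $A_2$.
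\item If $x_6=0$, the fibre is $y^2=\frac14x_3^{2p}-t(t^2+x_4^p)$. It is smooth if $x_4\neq0$, and singular only at the origin if $x_4=0$.
\end{itemize}
The total space of a deformation of a rational singularity over a smooth base has rational singularities \cite{Elkik}. So $C\smallsetminus\{0\}$ has rational Gorenstein singularities, which are canonical. In particular, the connected hypersurface $C$ is normal and irreducible.

A point of $C$ with nontrivial stabilizer in $\C^*$ satisfies $x_3=w=0$, or $x_4=t=0$, or $x_3=x_4=x_6=0$. These loci have codimension at least $2$ in $C$. Hence $Z_p$ is locally the quotient of a canonical singularity by a finite group acting freely in codimension one, and so it is klt. For the same reason the adjunction formula applies:
$$\omega_{Z_p}=\OO\left(6p-(13+5p)\right)=\OO(p-13).$$
Thus $Z_p$ is a klt Fano variety. Such varieties, and so their resolutions, are rationally connected \cite{Zhang}.
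\end{proof}

\subsection{A factorial complete intersection}

Let $Q\subset\PP^5$ be the smooth quadric $u_1v_1+u_2v_2+u_3v_3=0$. Let $Y\subset Q$ be the hypersurface
$$\sum_{i=1}^3(u_i^p+v_i^p)=0.$$
We put
$$a_i=u_iv_i,\qquad r_1=u_1u_2u_3,\qquad r_2=v_1v_2v_3.$$
On $Y$ we have $a_1+a_2+a_3=0$ and $r_1r_2=a_1a_2a_3$, as in the introduction.

\begin{prop}\label{factorial}
The threefold $Y$ is normal, and its divisor class group $\Cl(Y)$ is generated by the hyperplane class.
\end{prop}

The group $H=\mu_p^3$ acts on $Y$ by $u_i\mapsto\zeta_iu_i$, $v_i\mapsto\zeta_i^{-1}v_i$. We begin with the singularities.

\begin{lemma}\label{nodes}
If $p=7$, then $Y$ is smooth. If $p=11$, its singular points are ordinary double points. They form two free $H$-orbits, represented by $u=v=(1,\omega,\omega^2)$ for the two primitive cube roots of unity $\omega$.
\end{lemma}

\begin{proof}
A point of $Y$ is singular if and only if there is $\lambda\neq0$ with $u_i^{p-1}=\lambda v_i$ and $v_i^{p-1}=\lambda u_i$ for all $i$. Then $u_i^p=v_i^p=\lambda a_i$. So the $a_i$ are not all zero, and the nonzero ones satisfy $a_i^{p-2}=\lambda^2$. Since $\sum a_i=0$ and $p-2$ is odd, all three are nonzero. They have the same modulus, so their ratios are primitive cube roots of unity. This forces $3\mid p-2$, which excludes $p=7$.

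Let $p=11$. A unique element of $H$ moves a given singular point to one with $u=v$. At that point $u_i^9=\lambda$, and the ratios of the $u_i^2$ are primitive cube roots of unity. This gives the two stated points, which are indeed singular.

Write $\eta=(1,\omega,\omega^2)$. Local coordinates $(\varepsilon,\theta_1,\theta_2,\theta_3)$ on $Q$ at the point $u=v=\eta$ are given by
$$u_i=\eta_i(1+\varepsilon\eta_i^2)^{1/2}e^{\theta_i},\qquad v_i=\eta_i(1+\varepsilon\eta_i^2)^{1/2}e^{-\theta_i}.$$
The equation of $Y$ becomes $\sum\eta_i^2(1+\varepsilon\eta_i^2)^{11/2}\cosh(11\theta_i)=0$. Its lowest order part is the nondegenerate quadratic form
$$\tfrac{297}{8}\,\varepsilon^2+\tfrac{121}{2}\sum\eta_i^2\theta_i^2.\qedhere$$
\end{proof}

\begin{lemma}\label{independent}
For $p=11$, the singular points of $Y$ impose independent conditions on forms of degree $18$.
\end{lemma}

\begin{proof}
Evaluation at the singular points is $H$-equivariant, and its target is the sum of two copies of the regular representation. So it suffices to find, for each character $\chi\in(\Z/11)^3$, two forms of degree $18$ and character $\chi$ whose values at the two representatives are linearly independent.

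Lift $\chi$ to $m\in\Z^3$ with all $|m_i|\leq5$, and let $c=\max|m_i|$. If $\sum|m_i|$ is odd, replace a coordinate of absolute value $c$ by the lift of absolute value $11-c$. The new sum is even and at most $11+c$. In both cases we get a lift with $\sum|m_i|=18-2j$ and $j\geq1$.

Let $M$ be the product of the $u_i^{m_i}$ for $m_i\geq0$ and of the $v_i^{-m_i}$ for $m_i<0$. The monomials $Ma_1^j$ and $Ma_1^{j-1}a_2$ have degree $18$ and character $\chi$. They vanish at neither representative, and their ratio $a_2/a_1$ takes different values at the two.
\end{proof}

\begin{proof}[Proof of Proposition \ref{factorial}]
The threefold $Y$ is a complete intersection with isolated singularities. So it is normal, and $\Pic(Y)$ is generated by $\OO_Y(1)$ by the Grothendieck--Lefschetz theorem. This settles the case $p=7$.

For $p=11$ we use Cynk's defect formula \cite[Theorem 1]{Cynk}, in the following form. Let $Y$ be an ample hypersurface in a smooth projective fourfold $Q$, whose singularities are $\mu$ ordinary double points. Assume that
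$$H^2(Q,\Omega^1_Q)=H^3(Q,\Omega^1_Q(-Y))=0,$$
and that the double points impose independent conditions on $H^0(Q,K_Q+2Y)$. Then the blow-up $\widetilde Y$ of these points satisfies $h^{1,1}(\widetilde Y)=h^{1,1}(Q)+\mu$.

For our quadric the first vanishing is clear. The second is Serre dual to $H^1(Q,T_Q(7))=0$. This follows from the normal bundle sequence and the Euler sequence, because the partial derivatives of the quadric define a surjection $H^0(\OO_Q(8))^6\to H^0(\OO_Q(9))$. Moreover $K_Q+2Y=\OO_Q(18)$, so Lemma \ref{independent} gives the last hypothesis.

Hence $\Cl(Y)$ has rank one. The quotient $\Cl(Y)/\Pic(Y)$ embeds in the sum of the local class groups of the double points, which is torsion-free. So $\Cl(Y)=\Pic(Y)$.
\end{proof}

\subsection{An unramified symbol}

For nonzero elements $f,g$ of a field containing $\C$, let $(f,g)$ be the Brauer class of the symbol algebra of degree $p$. This symbol is bimultiplicative and alternating. It vanishes if an entry is a $p$-th power. By the Steinberg relation, it also vanishes if $g-f$ is a $p$-th power. Its residue at a valuation $\nu$ is, up to sign, the reduction of $f^{\nu(g)}/g^{\nu(f)}$ modulo $p$-th powers.

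We allow homogeneous entries of degree divisible by $p$. They are made into functions by dividing by a power of $h^p$, where $h$ is a homogeneous element of degree one. The class does not depend on $h$.

Let $G\simeq(\Z/p)^2$ be the subgroup $\zeta_1\zeta_2\zeta_3=1$ of $H$, and put $E=\C(Y)^G$. Capital letters denote $p$-th powers:
$$U_i=u_i^p,\qquad V_i=v_i^p,\qquad A_i=a_i^p,\qquad R_j=r_j^p.$$
The $a_i$ and the $r_j$ are $G$-invariant. Using $h=r_1/a_1$, we view all these as elements of $E$. Then $A_i$ and $R_j$ are $p$-th powers in $E$, and $\C(Y)=E(U_1^{1/p},U_2^{1/p})$.

\begin{prop}\label{symbol}
The class $\alpha=(U_1,U_2)\in\Br(E)$ is unramified and has order $p$.
\end{prop}

The use of $H^2(G,\C^*)$ to produce unramified classes on a quotient goes back to Saltman \cite{Saltman} and Bogomolov \cite{Bogomolov}. Batyrev and Kreuzer \cite{BK} used symbols of monomials to find Calabi--Yau threefolds with Brauer groups $\Z/2$, $\Z/3$ and $\Z/5$. The residue computation below is of the same kind as theirs.

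\begin{proof}
For $\chi\in(\Z/p)^2$, write $U^\chi=U_1^{\chi_1}U_2^{\chi_2}\in E^*/E^{*p}$. Since $U_iV_i=A_i$ and $U_1U_2U_3=R_1$, the six terms of the relation
\begin{equation}\label{six}
U_1+U_2+U_3+V_1+V_2+V_3=0
\end{equation}
have classes $U^\chi$, where $\chi$ runs over $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$. Any three vertices of this hexagon span a triangle of doubled area $1$, $2$ or $3$. So no three of them are collinear modulo $p$.

Let $\nu$ be a valuation of $E$, and let $\ell$ be the linear form $\chi\mapsto\nu(U^\chi)\bmod p$. If $\ell=0$, the residue of $\alpha$ is zero. Suppose that $\ell\neq0$. The terms of smallest valuation in (\ref{six}) have their exponents on one level line of $\ell$. There are at least two such terms, hence exactly two, say $T$ and $T'$. Then $-T/T'$ is a unit with reduction $1$. Its class is $U^\chi$ for some $\chi\neq0$. Choose $\chi'$ with $\det(\chi,\chi')=1$. Then
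$$\alpha=(U^\chi,U^{\chi'})=(-T/T',U^{\chi'}),$$
and its residue is again zero. So $\alpha$ is unramified.

It remains to prove that $\alpha\neq0$. Let $\psi_1,\psi_2:G\to\Z/p$ be the characters by which $G$ acts on $u_1$ and $u_2$. For a suitable primitive $p$-th root of unity $\zeta$, the class $\alpha$ is the image of the cocycle $(g,g')\mapsto\zeta^{\psi_1(g)\psi_2(g')}$ under
$$H^2(G,\C^*)\to H^2(G,\C(Y)^*)\subset\Br(E).$$
This cocycle is not symmetric, so it is nonzero in $H^2(G,\C^*)$. The kernel of the map is a quotient of $H^1(G,\C(Y)^*/\C^*)$. The group $\Div(Y)$ of Weil divisors is a permutation module, so $H^1(G,\Div(Y))=0$. Therefore
$$H^1(G,\C(Y)^*/\C^*)=\operatorname{coker}\left(\Div(Y)^G\to\Cl(Y)^G\right).$$
This group vanishes by Proposition \ref{factorial}, because the hyperplane section $u_1=0$ is $G$-invariant.
\end{proof}

\subsection{Descent to $Z_p$}

\begin{lemma}\label{descent}
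The field $E$ is an extension of $\C(Z_p)$ of degree dividing $12$. The class $\alpha$ is the restriction of $(t,w)\in\Br(\C(Z_p))$.
\end{lemma}

\begin{proof}
We work in the field $\widehat E$ of $G$-invariant rational functions on the affine cone over $Y$. It is generated by $a_1,a_2,a_3,r_1,U_1,U_2$. We make the following substitutions, the last three of which are mutations in the sense of \cite{ACGK}:
\begin{equation}\label{mutations}
\begin{gathered}
s=U_1U_2,\qquad z=U_2+V_1=\frac{U_2(s+A_1)}{s},\\
t=s+zV_3=s\left(1+\frac{A_3z}{R_1}\right),\qquad w=z(t+A_3).
\end{gathered}
\end{equation}
None of these functions is zero, as one sees at the point $u=(1,-1,0)$, $v=0$. So the substitutions can be inverted one after the other, and $\widehat E=\C(a_i,r_j,t,w)$.

We have $z(U_1+V_2)=(s+A_1)(s+A_2)/s$, $U_3=R_1/s$ and $V_3=A_3s/R_1$. Multiplying (\ref{six}) by $sz$ thus gives
$$s^2\left(1+\frac{A_3z}{R_1}\right)+s(z^2+A_1+A_2)+R_1z+A_1A_2=0.$$
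Multiply by $1+A_3z/R_1$ and use $R_1R_2=A_1A_2A_3$. We obtain
$$(t+A_3)z^2+(R_1+R_2)z+(t+A_1)(t+A_2)=0.$$
After a last multiplication by $t+A_3$, this is equation (\ref{Zp}).

Put $x_3=r_1+r_2$, $x_4=a_1a_2+a_1a_3+a_2a_3$ and $x_6=a_1a_2a_3$. Then $\widehat E$ is the splitting field of a cubic and a quadratic polynomial over $\C(x_3,x_4,x_6,t,w)$, so its degree over this field divides $12$. In particular the latter field has transcendence degree $4$. It is therefore the function field of the irreducible cone over $Z_p$. The functions $x_3,x_4,x_6,t,w$ have degrees $3,4,6,2p,3p$. Passing to functions of degree zero gives the first assertion.

Finally, the symbols $(s,s+A_1)$, $(1+A_3z/R_1,z)$ and $(t,t+A_3)$ vanish, since $A_1$, $A_3$ and $R_1$ are $p$-th powers. By (\ref{mutations}),
$$(U_1,U_2)=(s,U_2)=(s,z)=(t,z)=(t,w).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
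Let $d=[E:\C(Z_p)]$, which is prime to $p$. The class $(t,w)\in\Br(\C(Z_p))$ has order $p$, because it restricts to $\alpha\neq0$. The class $d\cdot(t,w)$ is the corestriction of $\alpha$, so it is unramified by Proposition \ref{symbol} and (B1). Hence $(t,w)$ is unramified, and it belongs to the Brauer group of every resolution of $Z_p$. These resolutions are rationally connected by Proposition \ref{RC}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGK} M. Akhtar, T. Coates, S. Galkin, A. Kasprzyk, \emph{Minkowski polynomials and mutations}, SIGMA 8 (2012), 094.

\bibitem{AM} M. Artin, D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. 25 (1972), 75--95.

\bibitem{ABP} A. Auel, C. B\"ohning, A. Pirutka, \emph{Stable rationality of quadric and cubic surface bundle fourfolds}, Eur. J. Math. 4 (2018), 732--760.

\bibitem{BK} V. Batyrev, M. Kreuzer, \emph{Integral cohomology and mirror symmetry for Calabi--Yau 3-folds}, arXiv:math/0505432.

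\bibitem{Bogomolov} F. Bogomolov, \emph{The Brauer group of quotient spaces of linear representations}, Izv. Akad. Nauk SSSR Ser. Mat. 51 (1987).

\bibitem{BNS} S. Boissi\`ere, M. Nieper-Wi\ss kirchen, A. Sarti, \emph{Smith theory and irreducible holomorphic symplectic manifolds}, J. Topol. 6 (2013).

\bibitem{Bourbaki} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, 1968.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene, A. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{CS} J. Conway, N. Sloane, \emph{Sphere packings, lattices and groups}, third edition, Springer, 1999.

\bibitem{Corn} P. Corn, \emph{The Brauer--Manin obstruction on del Pezzo surfaces of degree 2}, Proc. London Math. Soc. 95 (2007).

\bibitem{Cynk} S. Cynk, \emph{Defect of a nodal hypersurface}, Manuscripta Math. 104 (2001), 325--331.

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

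\bibitem{DO} I. Dolgachev, D. Ortland, \emph{Point sets in projective spaces and theta functions}, Ast\'erisque 165 (1988).

\bibitem{Dynkin} E. Dynkin, \emph{Semisimple subalgebras of semisimple Lie algebras}, Mat. Sbornik 30 (1952).

\bibitem{Elkik} R. Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. 47 (1978).

\bibitem{EJ} A.-S. Elsenhans, J. Jahnel, \emph{Moduli spaces and the inverse Galois problem for cubic surfaces}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{GHS} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Kawamata} Y. Kawamata, \emph{Boundedness of $\Q$-Fano threefolds}, Contemp. Math. 131 (1992).

\bibitem{KollarBook} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KollarCubic} J. Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu 1 (2002).

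\bibitem{Menet} G. Menet, \emph{On the integral cohomology of quotients of manifolds by cyclic groups}, J. Math. Pures Appl. 119 (2018).

\bibitem{Nikulin} V. Nikulin, \emph{Finite automorphism groups of K\"ahler K3 surfaces}, Trudy Moskov. Mat. Obshch. 38 (1979).

\bibitem{OR} J. C. Ottem, J. V. Rennemo, \emph{Fano varieties with torsion in the third cohomology group}, with an appendix by J. Koll\'ar, J. Reine Angew. Math. (2024), arXiv:2309.10793.

\bibitem{Pirutka} A. Pirutka, \emph{Cubic surface bundles and the Brauer group}, arXiv:2312.00144.

\bibitem{Prokhorov} Yu. Prokhorov, \emph{The rationality problem for conic bundles}, Russian Math. Surveys 73 (2018), arXiv:1712.05564.

\bibitem{STV} C. Salgado, D. Testa, A. V\'arilly-Alvarado, \emph{On the unirationality of del Pezzo surfaces of degree two}, J. London Math. Soc. 90 (2014).

\bibitem{Saltman} D. Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. 77 (1984).

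\bibitem{SD} P. Swinnerton-Dyer, \emph{The Brauer group of cubic surfaces}, Math. Proc. Cambridge Philos. Soc. 113 (1993).

\bibitem{Verjovsky} A. Verjovsky, \emph{Torsion cycles in projective threefolds: from Serre's construction to Artin--Mumford}, arXiv:2610.25417.

\bibitem{Zhang} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
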